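\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\divv}{div}

\title[The Subspace Theorem in arbitrary position]{On the Subspace Theorem for hypersurfaces \\ in arbitrary position}
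\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Subspace Theorem of Evertse--Ferretti and the Second Main Theorem of Ru keep their constant $n+1$ for hypersurfaces in arbitrary position, once a multiplier ideal is subtracted as in a conjecture of Vojta.
The proof rests on a lower bound for the expected vanishing order of a valuation.
\end{abstract}

\maketitle

\section{Introduction}

A basic question of Diophantine approximation, and of Nevanlinna theory, is how closely the rational points or the entire curves of a projective variety can approach a collection of divisors. For hyperplanes in $\PP^n$ the answer is given by Schmidt's Subspace Theorem and by Cartan's Second Main Theorem. Following Faltings--W\"ustholz \cite{FW94} and Corvaja--Zannier \cite{CZ04}, Evertse and Ferretti \cite{EF08} treated hypersurface sections $D_1,\dots,D_q\in|L|$ of any projective variety $X$ of dimension $n$: if no $n+1$ of them meet, then the sum of their proximity functions is at most $(n+1+\eps)h_L$ outside a proper closed subset. The analogue for entire curves is due to Ru \cite{Ru09}. These results were extended to other divisors and to closed subschemes in \cite{Aut11, RV20, HL21, RW22, Voj23}, under hypotheses of general position or of proper intersection.

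Without such a hypothesis the inequality is false, and the known substitutes enlarge the constant. Quang \cite{Qua22} and, for weighted closed subschemes, Heier and Levin \cite{HL23} multiply $n+1$ by the largest ratio between the number of targets containing a subvariety and the codimension of that subvariety. The bounds of Nochka type in \cite{HL23} also grow with the number of targets through a point.

Vojta \cite{Voj12} proposed instead to leave the constant alone and to subtract a local term. Let $\fa$ be a non-zero ideal sheaf on a smooth projective variety $X$, and let $\cJ^-(\fa)$ be the multiplier ideal $\cJ(\fa^{1-\eps})$ for $0<\eps\ll1$. For rational points his conjecture reads
\begin{equation}\label{eq:vojta}
m(\fa,x)-m(\cJ^-(\fa),x)\leq -h_{K_X}(x)+\eps h_L(x)+O(1)
\end{equation}
outside a proper closed subset, where $m$ denotes the proximity function and $L$ is big.

Here we ask whether the same correction removes the hypothesis of general position from the theorems of Evertse--Ferretti and Ru. As far as we know, this had not been decided even for hypersurfaces in $\PP^n$. Our main theorem says that it does. By an \emph{$L$-ideal} we mean a formal product $\fa=\fa_1^{c_1}\cdots\fa_e^{c_e}$, where the $c_j$ are non-negative real numbers and each $\fa_j$ is the base ideal of a non-zero subspace of $H^0(X,L)$. For instance, every divisor $\sum c_jD_j$ with $D_j\in|L|$ and $c_j\geq 0$ is an $L$-ideal. Weil functions are denoted by $\lambda$.

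\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n\geq1$, let $L$ be a big line bundle on $X$, let $\fa^{(1)},\dots,\fa^{(q)}$ be $L$-ideals, and let $\eps>0$.
\begin{enumerate}
\item Suppose that these data are defined over a number field $k$, and let $\Sigma$ be a finite set of places of $k$. Then
\[
\sum_{w\in\Sigma}\max_{l}\Bigl(\lambda_{\fa^{(l)},w}(x)-\lambda_{\cJ^-(\fa^{(l)}),w}(x)\Bigr)\leq(n+1+\eps)h_L(x)+O(1)
\]
for all $x\in X(k)$ outside a proper Zariski closed subset.
\item If $\varphi\colon\CC\to X$ is a holomorphic map with Zariski dense image, then
\[
\int_0^{2\pi}\max_{l}\Bigl(\lambda_{\fa^{(l)}}-\lambda_{\cJ^-(\fa^{(l)})}\Bigr)\bigl(\varphi(re^{i\theta})\bigr)\frac{d\theta}{2\pi}\leq(n+1+\eps)T_{\varphi,L}(r)
\]
for all $r>0$ outside a set of finite Lebesgue measure.
\end{enumerate}
\end{theorem}

Thus \eqref{eq:vojta} holds for every $L$-ideal with $(n+1)L$ in place of $-K_X$, whatever the number of factors, their exponents and their position. This is not a proof of Vojta's conjecture: for hypersurfaces of degree $d$ in $\PP^n$ our bound is $d$ times the conjectural one, as is the bound of Evertse--Ferretti in general position. When $L$ is ample and the $\fa^{(l)}$ are log canonical, so that no correction occurs, the theorem follows from \cite{HL23}.

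The correction can be made explicit. Sections $f_0,\dots,f_n$ of $L$ have a Jacobian
\[
\Jac(f)=f_0^{n+1}\,d(f_1/f_0)\wedge\dots\wedge d(f_n/f_0)\in H^0(X,K_X+(n+1)L),
\]
which is non-zero exactly when they are algebraically independent. On $\PP^n$ it is a constant multiple of $\det(\partial f_i/\partial x_j)$. So the next statement extends Schmidt's theorem from linearly independent linear forms to algebraically independent forms of any fixed degree.

\begin{cor}\label{cor:jac}
Let $X$, $L$, $k$, $\Sigma$ and $\eps$ be as in Theorem~\ref{thm:main}(1). Let $f=(f_0,\dots,f_n)$ run through a finite set of tuples of algebraically independent sections of $L$, defined over $k$ and possibly with common zeros. Then
\[
\sum_{w\in\Sigma}\max_{f}\Bigl(\sum_{j=0}^n\lambda_{f_j,w}(x)-\lambda_{\Jac(f),w}(x)\Bigr)\leq(n+1+\eps)h_L(x)+O(1)
\]
for all $x\in X(k)$ outside a proper Zariski closed subset. The term $\lambda_{\Jac(f),w}$ may be omitted for every tuple without common zeros. The corresponding statements for entire curves also hold.
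\end{cor}

When no tuple has a common zero we recover the theorems of Evertse--Ferretti and Ru. Proposition~\ref{prop:sharp} shows that the constant $n+1$ is optimal, and that without the Jacobian the optimal constant is $(n+1)^2$.

Both results come from an inequality for the expected vanishing order $S_L(v)$ of a valuation, an invariant from the theory of K-stability \cite{FO18, BJ20}. It can be read as a global theorem of Brian\c{c}on--Skoda type.

\begin{theorem}\label{thm:val}
Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be a big line bundle, and let $\fa$ be an $L$-ideal. Then every divisorial valuation $v$ over $X$ satisfies
\[
v(\fa)-v(\cJ^-(\fa))\leq(n+1)S_L(v).
\]
\end{theorem}

The arguments for divisors in general position use the fact that their equations form a regular sequence. In its absence we cut the section ring of $L$ into pieces, one for each Rees valuation of an auxiliary ideal. A power of a Jacobian then embeds each piece in a free module over a polynomial ring. The use of Jacobians to control integral closures goes back to Lipman and Sathaye \cite{LS81}. Averaging over all degrees of the section ring is borrowed from the study of K-stability through cones \cite{Li17}. The passage from valuations to Weil functions follows Autissier \cite{Aut11} and Ru--Vojta \cite{RV20}.

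\subsection*{Notation and conventions}
Number fields are embedded in $\CC$, varieties are geometrically irreducible, and geometric statements refer to $\CC$.
A \emph{valuation} is always divisorial: $v=c\ord_G$, where $c\in\QQ_{>0}$ and $G$ is a prime divisor on a smooth projective birational model $Y\to X$. Its log discrepancy is $A(v)=c(1+\ord_GK_{Y/X})$. The value of $v$ on a section of a line bundle is computed in a trivialisation at the centre of $v$. We extend $v(\fa)$ and $\lambda_\fa$ linearly to formal products of ideals.

By the definition of multiplier ideals \cite[Chapter~9]{Laz04}, for any point $\zeta\in X$, closed or not, a function $g\in\cO_{X,\zeta}$ lies in $\cJ^-(\fa)$ if and only if
\begin{equation}\label{eq:mult}
u(g)+A(u)\geq u(\fa)\quad\text{for all valuations $u$ which are non-negative on $\cO_{X,\zeta}$.}
\end{equation}

We write $R_m=H^0(X,mL)$, $N_m=\dim R_m$ and $R=\bigoplus_{m\geq0}R_m$. We set
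\[
S_m(v)=\frac1{mN_m}\max_{\cB}\sum_{h\in\cB}v(h),\qquad S_L(v)=\lim_{m\to\infty}S_m(v),
\]
where $\cB$ runs through the bases of $R_m$. The maximum is attained by any basis adapted to the filtration defined by $v$. The limit exists and is positive, and
\begin{equation}\label{eq:T}
v(h)\leq m(n+1)S_L(v)\quad\text{for } 0\neq h\in R_m;
\end{equation}
see \cite[\S\S2--3]{BJ20}. For Weil functions, heights and characteristic functions we follow \cite{RV20, Voj12}.

\section{Proofs}

Throughout, $X$ is a smooth projective variety of dimension $n$ and $L$ is big.

We shall use a standard property of logarithmic forms. Let $u$ be a valuation, let $\omega$ generate $K_X$ at its centre, let $h_1,\dots,h_n$ be non-zero rational functions, and write $dh_1\wedge\dots\wedge dh_n=J\omega$. Then
\begin{equation}\label{eq:log}
u(J)+A(u)\geq u(h_1)+\dots+u(h_n),
\end{equation}
with equality if the initial forms of the $h_i$ in $\gr_u\CC(X)$ are algebraically independent over $\CC$. Indeed, for $u=\ord_G$ the inequality says that $\bigwedge d\log h_i$ has at most a simple pole along $G$. If the initial forms are independent, then after replacing the $h_i$ by suitable monomials in them we may assume that $u(h_1)\neq0$ and that $h_2,\dots,h_n$ restrict to a transcendence basis of $\CC(G)$. The residue along $G$ is then non-zero.

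\medskip

Fix non-zero sections $f_1,\dots,f_d$ of $L$ with a common zero, and a log resolution $Y\to X$ of $\sum\divv(f_j)$. At the generic point $\xi$ of a stratum of the resulting simple normal crossing divisor, each $f_j$ is a unit times a monomial $y^{\alpha_j}$ in the local equations of the components through $\xi$. For every $\xi$ and every $I\subseteq\{1,\dots,d\}$ such that the vectors $\alpha_j$, $j\in I$, are linearly dependent, choose a non-trivial rational relation $\sum_{j\in I}r_j\alpha_j=0$. Let $\cH\subset\QQ^d$ be the union of the finitely many hyperplanes $\{b:\sum_{j\in I}r_jb_j=0\}$ obtained in this way.

For $b\in\ZZ_{>0}^d$ let $B$ be the least common multiple of the $b_j$, and let $\fb$ be the ideal sheaf locally generated by the $f_j^{B/b_j}$. Let $X'\to X$ be the normalised blow-up of $\fb$, and let $G_1,\dots,G_r$ be the prime divisors on $X'$ along which $\fb$ vanishes. The \emph{Rees valuations} $u_1,\dots,u_r$ are the multiples of the $\ord_{G_i}$ such that
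\[
\min_j u_i(f_j)/b_j=1.
\]
We call $b$ \emph{admissible} if $b\notin\cH$ and all the $u_i$ are integer valued. Multiplying $b$ by a positive integer does not change $\fb$ and multiplies the $u_i$ by that integer. Hence every $b\in\QQ_{>0}^d\setminus\cH$ has an admissible multiple.

For $\zeta\in X$ let $\Lambda(\zeta)$ be the set of indices $l$ such that $u_l$ is non-negative on $\cO_{X,\zeta}$. The integral closure of $\fb^t$ is the direct image of $\fb^t\cO_{X'}$ \cite[\S9.6]{Laz04}. So for $h\in\cO_{X,\zeta}$ and an integer $t\geq0$ we have
\begin{equation}\label{eq:rees}
u_l(h)\geq t\ \text{ for all } l\in\Lambda(\zeta)\quad\Longleftrightarrow\quad h^B\text{ is integral over }\fb^t\cO_{X,\zeta}.
\end{equation}

\begin{proposition}\label{prop:local}
Let $b$ be admissible and fix $i$. Let $\eta\in X$ be the centre of $u_i$, with local ring $\cO$ and residue field $\kappa$, and trivialise $L$ at $\eta$. Put
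\[
I=\{j:u_i(f_j)=b_j\},\qquad b_I=\sum_{j\in I}b_j,
\]
and let $\fc_t\subseteq\cO$ be the ideal of those $h$ with $u_l(h)\geq t$ for all $l\in\Lambda(\eta)$.
\begin{enumerate}
\item The initial forms $\bar f_j\in\gr_{u_i}\cO$, for $j\in I$, are algebraically independent over $\kappa$.
\item Let $M_t$ be the image of $\fc_t$ in $\gr^t_{u_i}\cO$. Then $M=\bigoplus_{t\geq0}M_t$ is a finitely generated torsion free module over $P=\kappa[\bar f_j:j\in I]$.
\item There is $J\in\cO$ such that $u_l(J)+A(u_l)\geq b_I$ for all $l\in\Lambda(\eta)$, with equality for $l=i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The normalised blow-up $Y'$ of $\fb\cO_Y$ dominates $X'$, so $G_i$ appears as a divisor on $Y'$ along which $\fb$ vanishes. Since $\fb\cO_Y$ is locally generated by monomials, $Y'\to Y$ is toroidal and this divisor is toroidal. Hence $u_i$ is a monomial valuation, with positive weights, at the generic point $\xi$ of a stratum of $Y$. Therefore $\gr_{u_i}\cO_{Y,\xi}$ is a polynomial ring over the residue field $\kappa(\xi)\supseteq\kappa$, and $\bar f_j$ is a non-zero multiple of the monomial with exponent $\alpha_j$. Any relation $\sum_{j\in I}r_j\alpha_j=0$ gives $\sum_{j\in I}r_jb_j=\sum_{j\in I}r_ju_i(f_j)=0$. As $b\notin\cH$, the $\alpha_j$ with $j\in I$ are linearly independent, and (1) follows.

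(2) Let $T$ be a variable. By \eqref{eq:rees}, the ring $\bigoplus_t\fc_tT^t$ is integral over its subring $\cO[f_1T^{b_1},\dots,f_dT^{b_d}]$. This subring is essentially of finite type over $\CC$, and $\CC(X)(T)$ is a finite extension of its fraction field. By finiteness of normalisation, $\bigoplus_t\fc_tT^t$ is a finite module over it. The natural homomorphism to $\gr_{u_i}\cO$ maps these two rings onto $M$ and $P$ respectively. Finally, $M$ is torsion free because $\gr_{u_i}\cO$ is a domain.

(3) Let $p$ be the codimension of $\eta$. The fibre of $G_i$ over $\eta$ has dimension $p-1$. The functions $f_j^{B/b_j}$ define a finite morphism from this fibre to $\PP^{d-1}_\kappa$, and the coordinates with $j\notin I$ vanish on the image. Thus $p\leq|I|$. On the other hand $\gr_{u_i}\CC(X)$ has transcendence degree $p$ over $\kappa$, so $|I|=p$ by (1).

Choose units $g_1,\dots,g_{n-p}\in\cO$ lifting a transcendence basis of $\kappa$ over $\CC$, and a generator $\omega$ of $K_X$ at $\eta$. Define $J\in\cO$ by
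\[
\bigwedge_{j\in I}df_j\wedge dg_1\wedge\dots\wedge dg_{n-p}=J\omega.
\]
For $l\in\Lambda(\eta)$, the inequality \eqref{eq:log} gives $u_l(J)+A(u_l)\geq\sum_{j\in I}u_l(f_j)\geq b_I$. For $l=i$ both inequalities are equalities, by (1) and the definition of $I$.
\end{proof}

The next proposition is the heart of the proof. For an integer $\ell\geq1$ and a non-zero homogeneous element $h\in R$ we put
\[
\phi_\ell(h)=\min_{1\leq i\leq r}\bigl(u_i(h)-\ell A(u_i)\bigr),\qquad z=\frac{\ell}{\ell+1}.
\]
All the series below converge, by \eqref{eq:T} and the polynomial growth of $N_m$.

\begin{proposition}\label{prop:basis}
Let $b$ be admissible. There is a constant $C$ such that, for every $\ell\geq1$, the vector space $R$ has a basis $\cB$ of homogeneous elements with
\[
\sum_{h\in\cB}\phi_\ell(h)z^{\deg h}\geq-C\sum_{h\in\cB}z^{\deg h}.
\]
\end{proposition}

\begin{proof}
For $t\in\ZZ$ and $1\leq i\leq r+1$, let $R_m^{t,i}$ be the space of those $h\in R_m$ such that
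\[
u_l(h)-\ell A(u_l)\geq t\ \text{ for all } l,\quad\text{with strict inequality for } l<i.
\]
The numbers $u_l(h)$ and $A(u_l)$ are integers, so $R_m^{t,r+1}=R_m^{t+1,1}$. Hence these spaces form a decreasing filtration of $R_m$, which starts at $R_m$ and ends at $0$. If $h\in R_m^{t,i}\setminus R_m^{t,i+1}$, then $\phi_\ell(h)=t$.

Fix $i\leq r$, use the notation of Proposition~\ref{prop:local}, and set
\[
Q_m=\bigoplus_{t\in\ZZ}R_m^{t,i}/R_m^{t,i+1}.
\]
Since $M$ is finitely generated and torsion free, it has a degree preserving embedding in a graded free $P$-module $F$ of finite rank. Let $(e_\gamma)$ be a homogeneous basis of $F$. We choose $C$ so that $\deg e_\gamma\geq-C$ for all $\gamma$ and for all $i$. This choice does not involve $\ell$.

Let $h\in R_m^{t,i}$, and view it as an element of $\cO$. By Proposition~\ref{prop:local}(3) we have
\[
u_l(hJ^\ell)\geq t+\ell b_I\quad\text{for all } l\in\Lambda(\eta),
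\]
and for $l=i$ the inequality is strict if and only if $h\in R_m^{t,i+1}$. In particular the summands of $Q_m$ with $t+\ell b_I<0$ vanish. On the others, we send $h$ to the class of $hJ^\ell$ in $M_{t+\ell b_I}$. This defines an injective $\CC$-linear map $\theta_m\colon Q_m\to F$. If $j\in I$, then $u_l(f_j)\geq b_j$ for all $l$. Thus multiplication by $f_j$ induces a map $Q_m\to Q_{m+1}$ which raises $t$ by $b_j$, and
\[
\theta_{m+1}(f_jh)=\bar f_j\,\theta_m(h).
\]

Order the monomials $\mu=\bar f^\alpha e_\gamma$ of $F$ lexicographically in $(\gamma,\alpha)$. Consider the homogeneous elements of $\theta_m(Q_m)$ which have the same degree as $\mu$ and involve no monomial larger than $\mu$. Their coefficients of $\mu$ form a finite dimensional $\CC$-subspace $\Gamma_m(\mu)\subseteq\kappa$, and the last formula gives
\begin{equation}\label{eq:shift}
\Gamma_m(\mu)\subseteq\Gamma_{m+1}(\bar f_j\mu)\quad\text{for } j\in I.
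\end{equation}
For each $m$ and $\mu$, choose a basis of $\Gamma_m(\mu)$ and lift it to $R_m^{t,i}$, where $t+\ell b_I=\deg\mu$. Let $\cB_i$ be the set of all these lifts. Its elements of degree $m$ give a basis of $Q_m$, so $\cB=\cB_1\sqcup\dots\sqcup\cB_r$ is a basis of $R$. If $h\in\cB_i$ comes from the monomial $\bar f^{\alpha(h)}e_\gamma$, then
\begin{equation}\label{eq:degree}
\phi_\ell(h)=\sum_{j\in I}b_j\alpha_j(h)+\deg e_\gamma-\ell b_I\geq\sum_{j\in I}b_j\bigl(\alpha_j(h)-\ell\bigr)-C.
\end{equation}

Fix $j\in I$, and let $W(s)$ be the sum of $z^{\deg h}$ over those $h\in\cB_i$ with $\alpha_j(h)=s$. By \eqref{eq:shift} we have $W(s+1)\geq zW(s)$ for all $s\geq0$. Therefore
\[
\sum_{s\geq0}sW(s)=\sum_{s\geq0}(s+1)W(s+1)\geq z\sum_{s\geq0}sW(s)+z\sum_{s\geq0}W(s).
\]
Since $z/(1-z)=\ell$, this means that $\sum_{h\in\cB_i}(\alpha_j(h)-\ell)z^{\deg h}\geq0$. We conclude by combining this with \eqref{eq:degree} and summing over $i$.
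\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:val}]
We may assume that $v(\fa)>0$. Choose a basis of $R_1$ adapted to the filtration defined by $v$, and let $f_1,\dots,f_d$ be its elements with $v(f_j)>0$. There is at least one, and they all vanish at the centre $\zeta$ of $v$. Fix $0<\eps<1$ and choose $b\in\QQ^d\setminus\cH$ with
\[
(1-\eps)v(f_j)\leq b_j\leq v(f_j)\quad\text{for all } j.
\]
We shall prove that
\begin{equation}\label{eq:goal}
(1-\eps)v(\fa)-v(\cJ^-(\fa))\leq(n+1)S_L(v).
\end{equation}
This inequality is homogeneous in $v$. After multiplying $v$ and $b$ by the same integer, we may assume that $b$ is admissible.

Let $\fa'$ be one of the factors of $\fa$, with $v(\fa')>0$. Every section in the subspace which defines $\fa'$ is a linear combination of those $f_j$ with $v(f_j)\geq v(\fa')$. As $u_l(f_j)\geq b_j$, we get $u_l(\fa')\geq(1-\eps)v(\fa')$. Hence
\[
u_l(\fa)\geq s:=(1-\eps)v(\fa)\quad\text{for all } l.
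\]
Choose $g$ in the stalk of $\cJ^-(\fa)$ at $\zeta$ with $v(g)=v(\cJ^-(\fa))$. By \eqref{eq:mult} we have $u_l(g)+A(u_l)\geq s$ for $l\in\Lambda(\zeta)$.

Trivialise $L$ at $\zeta$, and let $h\in R$ be homogeneous and non-zero. Then
\[
u_l(hg^\ell)\geq\phi_\ell(h)+\ell s\quad\text{for all } l\in\Lambda(\zeta).
\]
Let $t$ be the round-up of the right hand side. If $t>0$, then $(hg^\ell)^B$ is integral over $\fb^t\cO_{X,\zeta}$ by \eqref{eq:rees}. Since $v(\fb)\geq B$, this gives $v(hg^\ell)\geq t$, which is also true if $t\leq0$. Thus
\[
v(h)\geq\phi_\ell(h)+\ell\bigl(s-v(g)\bigr).
\]
Summing over the basis of Proposition~\ref{prop:basis}, we obtain
\[
\sum_m mN_mS_m(v)z^m\geq\sum_{h\in\cB}v(h)z^{\deg h}\geq\Bigl(\ell\bigl(s-v(g)\bigr)-C\Bigr)\sum_mN_mz^m.
\]
Now let $\ell\to\infty$. We have $1-z=1/(\ell+1)$, $N_m\sim\vol(L)m^n/n!$ and $S_m(v)\to S_L(v)$. Therefore
\[
\sum_mN_mz^m\sim\vol(L)\ell^{n+1},\qquad\sum_mmN_mS_m(v)z^m\sim(n+1)S_L(v)\vol(L)\ell^{n+2}.
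\]
As $C$ does not depend on $\ell$, this proves \eqref{eq:goal}. Finally we let $\eps\to0$.
\end{proof}

We now turn to Weil functions. The only analytic and arithmetic input is the following form of the theorems of Schmidt and Cartan, for which we refer to \cite[\S2]{RV20}. Let $m$ be large, let $\cB$ run through a finite set of bases of $R_m$ defined over $k$, and let $\eps>0$. Then
\begin{equation}\label{eq:schmidt}
\sum_{w\in\Sigma}\max_{\cB}\sum_{h\in\cB}\lambda_{h,w}(x)\leq(N_m+\eps)\,m\,h_L(x)+O(1)
\end{equation}
for $x\in X(k)$ outside a proper closed subset. For a Zariski dense entire curve $\varphi$ and complex bases, the same holds with the sum over $\Sigma$ replaced by the mean over the circle of radius $r$, and $h_L$ replaced by $T_{\varphi,L}(r)$, for $r$ outside a set of finite measure. The next proposition is a variant of the method of \cite{Aut11, RV20}; we include the proof.

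\begin{proposition}\label{prop:transfer}
Let $c>0$, and let $\Psi_1,\dots,\Psi_q$ be $\RR$-divisors on a smooth projective birational model $Y\to X$, all defined over $k$. Assume that $v(\Psi_l)\leq cS_L(v)$ for all $l$ and all valuations $v$. Then for every $\eps>0$ we have
\[
\sum_{w\in\Sigma}\max_l\lambda_{\Psi_l,w}(x)\leq(c+\eps)h_L(x)+O(1)
\]
for $x\in X(k)$ outside a proper closed subset. Over $\CC$, the corresponding inequality holds for Zariski dense entire curves.
\end{proposition}

\begin{proof}
We are free to enlarge $k$, replacing $\Sigma$ by the set of places above it. After blowing up, we may write $\Psi_l=\sum_ie_{li}E_i$, where $\sum E_i$ has simple normal crossings. After blowing up the strata in order of increasing dimension, we may also assume that every non-empty intersection of the $E_i$ is irreducible. Put $\sigma=\min_iS_L(\ord_{E_i})>0$, and choose a positive integer $K$ with $\sum_i|e_{li}|\leq\eps K\sigma$ for all $l$.

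Consider the finitely many vectors $t=(t_i)$ of non-negative integers such that $\max t_i=K$ and $E_t=\bigcap_{t_i>0}E_i$ is not empty. Let $v_t$ be the monomial valuation with weights $t_i$ at the generic point of $E_t$. Then $v_t(\Psi_l)=\sum_ie_{li}t_i$. Moreover $S_L(v_t)\geq K\sigma$, because $v_t\geq t_i\ord_{E_i}$ on sections. Choose a large $m$, and for each $t$ a basis $\cB_t$ of $R_m$ defined over $k$, such that
\begin{equation}\label{eq:choice}
(c+\eps)S_L(v_t)\leq\frac{c+2\eps}{mN_m}\sum_{h\in\cB_t}v_t(h).
\end{equation}
For $a>0$, consider the sum of the ideals $\cO_Y(-\sum\alpha_iE_i)$ over all $\alpha\geq0$ with $\sum\alpha_it_i\geq a$. The quotient of $\cO_Y$ by this ideal is a successive extension of line bundles on $E_t$, so membership in the ideal can be tested at the generic point of $E_t$. Hence it contains the local equations of every section $h$ with $v_t(h)\geq a$. Normalising the Weil functions of the $E_i$ to be non-negative, we deduce that
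\begin{equation}\label{eq:weil}
\lambda_{h,w}\geq\min\Bigl\{\sum\alpha_i\lambda_{E_i,w}:\alpha\geq0,\ \sum\alpha_it_i\geq v_t(h)\Bigr\}-O(1)\quad\text{for } h\in\cB_t.
\end{equation}

Fix $w\in\Sigma$, and a point $x$ outside the images of all the divisors in play and of the exceptional locus. Put $\tau_i=\lambda_{E_i,w}(x)$. There is a constant $C_0$, independent of $x$, such that the $E_i$ with $\tau_i>C_0$ have a common point. Suppose that there is at least one such index. Put $\rho=\max\tau_i/K$, and set $t_i=\lfloor\tau_i/\rho\rfloor$ if $\tau_i>C_0$ and $t_i=0$ otherwise. Then $t$ is one of our vectors, and $0\leq\tau_i-\rho t_i\leq\rho+C_0$. Thus
\[
\lambda_{\Psi_l,w}(x)\leq\rho\bigl(v_t(\Psi_l)+\eps K\sigma\bigr)+O(1)\leq\rho(c+\eps)S_L(v_t)+O(1).
\]
On the other hand, \eqref{eq:weil} gives $\lambda_{h,w}(x)\geq\rho v_t(h)-O(1)$ for $h\in\cB_t$. By \eqref{eq:choice} we get
\[
\max_l\lambda_{\Psi_l,w}(x)\leq\frac{c+2\eps}{mN_m}\max_t\sum_{h\in\cB_t}\lambda_{h,w}(x)+O(1).
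\]
This also holds if all $\tau_i\leq C_0$, since then the left hand side is bounded above and the right hand side is bounded below. Summing over $w$ and applying \eqref{eq:schmidt}, we obtain the assertion with $(c+2\eps)(1+\eps)$ in place of $c+\eps$, which is enough.

For an entire curve we integrate the same pointwise inequality over circles. The bounded term is absorbed because $T_{\varphi,L}(r)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a model $Y$ on which the factors of the $\fa^{(l)}$ and the ideals $\cJ^-(\fa^{(l)})$ become invertible. Let $\Psi_l$ be the $\RR$-divisor of $\fa^{(l)}$ minus the divisor of $\cJ^-(\fa^{(l)})$. By Theorem~\ref{thm:val}, the hypothesis of Proposition~\ref{prop:transfer} holds with $c=n+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jac}]
Let $\fa$ be the $L$-ideal given by $\sum_j\divv(f_j)$. Since
\[
\frac{\Jac(f)}{f_0\cdots f_n}=d\log\frac{f_1}{f_0}\wedge\dots\wedge d\log\frac{f_n}{f_0},
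\]
the inequality \eqref{eq:log} gives $u(\Jac(f))+A(u)\geq u(\fa)$ for every valuation $u$. By \eqref{eq:mult}, the local equations of $\Jac(f)$ lie in $\cJ^-(\fa)$. Hence Theorem~\ref{thm:val} yields
\begin{equation}\label{eq:jac}
\sum_{j=0}^nv(f_j)-v(\Jac(f))\leq(n+1)S_L(v)\quad\text{for all } v.
\end{equation}

Now suppose that the $f_j$ have no common zero. They define a generically finite morphism $X\to\PP^n$ of degree $e=\vol(L)$. As $L$ is big, for some $m_0$ there are $g_1,\dots,g_e\in R_{m_0}$ which are linearly independent over $\CC(\PP^n)$. The products $g_if^\alpha$ with $|\alpha|=m$ are linearly independent in $R_{m+m_0}$. Their number is asymptotic to $N_{m+m_0}$, and the mean value of $v$ on them is at least $\frac m{n+1}\sum_jv(f_j)$. Completing them to a basis and letting $m\to\infty$, we see that \eqref{eq:jac} holds without the Jacobian.

It remains to apply Proposition~\ref{prop:transfer}, with one divisor $\Psi_l$ for each tuple.
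\end{proof}

\begin{remark}
\begin{enumerate}
\item Suppose that the initial forms of $f_1/f_0,\dots,f_n/f_0$ with respect to $v$ are algebraically independent. Then the left hand side of \eqref{eq:jac} is equal to $A(v)$. So every such valuation satisfies $A(v)\leq(n+1)S_L(v)$, whatever the base locus of the $f_j$. Equality holds for monomial valuations on $\PP^n$ with $L=\cO(1)$.
\item Since $L$ is only required to be big, all the results apply to a resolution of a singular projective variety.
\end{enumerate}
\end{remark}

We finish by measuring the effect of the Jacobian. For $0\leq\gamma\leq1$, let $c_n(\gamma)$ be the least constant which can replace $n+1$ in the inequality of Corollary~\ref{cor:jac}, for all data of dimension $n$, when $\lambda_{\Jac(f),w}$ is replaced by $\gamma\lambda_{\Jac(f),w}$.

\begin{proposition}\label{prop:sharp}
We have
\[
\max\bigl\{n+1,\ (1-\gamma)(n+1)^2\bigr\}\leq c_n(\gamma)\leq\gamma(n+1)+(1-\gamma)(n+1)^2.
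\]
In particular $c_n(1)=n+1$ and $c_n(0)=(n+1)^2$, and no fixed $\gamma<1$ gives the constant $n+1$ in every dimension.
\end{proposition}

\begin{proof}
By \eqref{eq:T} we have $\sum_jv(f_j)\leq(n+1)^2S_L(v)$. The upper bound follows by taking a convex combination with \eqref{eq:jac} and applying Proposition~\ref{prop:transfer}.

For the lower bound take $k=\QQ$, $X=\PP^n$ and $L=\cO(d)$, with the standard non-negative Weil functions. For $0\leq i\leq n$ consider the tuple $f=(x_i^{d-1}x_0,\dots,x_i^{d-1}x_n)$. Its Jacobian is a constant multiple of $x_i^{(d-1)(n+1)}$, so
\[
\sum_j\lambda_{f_j,w}-\gamma\lambda_{\Jac(f),w}=\sum_j\lambda_{x_j,w}+(1-\gamma)(d-1)(n+1)\lambda_{x_i,w}.
\]
Let $\Sigma$ consist of the infinite place and of distinct primes $p_0,\dots,p_n$. The point $x=[p_0^{a_0}:\dots:p_n^{a_n}]$, with integers $a_i\geq0$, has height $h(x)=\max_ia_i\log p_i$ and satisfies $\lambda_{x_i,p_i}(x)=a_i\log p_i$. For $0<\eps<1$, the points of this form with $a_i\log p_i\geq(1-\eps)h(x)$ for all $i$ are Zariski dense, because their coordinate vectors contain products of $n+1$ arbitrarily large finite sets. Evaluating the inequality at these points, with the $i$-th tuple at the place $p_i$, and letting $\eps\to0$, we find
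\[
d\,c_n(\gamma)\geq(n+1)\bigl(1+(1-\gamma)(d-1)(n+1)\bigr).
\]
The two lower bounds follow by taking $d=1$ and by letting $d\to\infty$.
\end{proof}

\begin{thebibliography}{Qua22}

\bibitem[Aut11]{Aut11}
P.~Autissier, \emph{Sur la non-densit\'e des points entiers}, Duke Math. J. \textbf{158} (2011), 13--27.

\bibitem[BJ20]{BJ20}
H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

\bibitem[CZ04]{CZ04}
P.~Corvaja and U.~Zannier, \emph{On a general Thue's equation}, Amer. J. Math. \textbf{126} (2004), 1033--1055.

\bibitem[EF08]{EF08}
J.-H. Evertse and R.~G. Ferretti, \emph{A generalization of the Subspace Theorem with polynomials of higher degree}, Diophantine approximation, Dev. Math., vol.~16, Springer, 2008, pp.~175--198.

\bibitem[FO18]{FO18}
K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. (2) \textbf{70} (2018), 511--521.

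\bibitem[FW94]{FW94}
G.~Faltings and G.~W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem[HL21]{HL21}
G.~Heier and A.~Levin, \emph{A generalized Schmidt subspace theorem for closed subschemes}, Amer. J. Math. \textbf{143} (2021), 213--226.

\bibitem[HL23]{HL23}
G.~Heier and A.~Levin, \emph{A Schmidt--Nochka theorem for closed subschemes in subgeneral position}, arXiv:2308.11460 (2023).

\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Ergeb. Math. Grenzgeb. (3), vol.~49, Springer, 2004.

\bibitem[Li17]{Li17}
C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017), 3147--3218.

\bibitem[LS81]{LS81}
J.~Lipman and A.~Sathaye, \emph{Jacobian ideals and a theorem of Brian\c{c}on--Skoda}, Michigan Math. J. \textbf{28} (1981), 199--222.

\bibitem[Qua22]{Qua22}
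S.~D. Quang, \emph{Generalizations of degeneracy second main theorem and Schmidt's subspace theorem}, Pacific J. Math. \textbf{318} (2022), 153--188.

\bibitem[Ru09]{Ru09}
M.~Ru, \emph{Holomorphic curves into algebraic varieties}, Ann. of Math. (2) \textbf{169} (2009), 255--267.

\bibitem[RV20]{RV20}
M.~Ru and P.~Vojta, \emph{A birational Nevanlinna constant and its consequences}, Amer. J. Math. \textbf{142} (2020), 957--991.

\bibitem[RW22]{RW22}
M.~Ru and J.~T.-Y. Wang, \emph{The Ru--Vojta result for subvarieties}, Int. J. Number Theory \textbf{18} (2022), 61--74.

\bibitem[Voj12]{Voj12}
P.~Vojta, \emph{Multiplier ideal sheaves, Nevanlinna theory, and Diophantine approximation}, Number theory, analysis and geometry, Springer, 2012, pp.~647--658.

\bibitem[Voj23]{Voj23}
P.~Vojta, \emph{Birational Nevanlinna constants, beta constants, and diophantine approximation to closed subschemes}, J. Th\'eor. Nombres Bordeaux \textbf{35} (2023), 17--61.

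\end{thebibliography}

\end{document}
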